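\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\lra}{\longrightarrow}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
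\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}

\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\newtheorem*{Remarks}{Remarks}
\newtheorem*{Example}{Example}

\begin{document}

\title{Abelian Subalgebras of Lie Algebras and Abelian Subgroups of $p$-Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\fg$ be a complex Lie algebra whose abelian subalgebras have dimension at most $n$. We prove that $\dim\fg\le \frac{1}{8}n^2+O(n\log n)$. The constant $\frac18$ is best possible; it replaces the constant $\frac12$ of the earlier upper bounds. The same estimate holds for associative algebras and for nilpotent Lie algebras over any algebraically closed field. The main step shows that a nilpotent Lie algebra of this kind has a subalgebra of class at most two and codimension $O(n\log n)$. An analogous reduction shows that every group of order $p^N$ has an abelian subgroup of order at least $p^{(2-o(1))\sqrt{N}}$, which improves the exponent $\sqrt{2N}$ in the classical bound of Miller and Burnside.
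\end{abstract}

\maketitle

\section*{Introduction}
A maximal abelian normal subgroup of a finite $p$-group is its own centralizer. This observation leads to a bound going back to Miller and Burnside (see \cite{Bu} and \cite[(III.7.3)]{Hu}): if the abelian subgroups of a group of order $p^N$ have order at most $p^n$, then
\[ N \le \tfrac{1}{2}n(n+1).\]
After earlier examples by Alperin \cite{Al}, Ol'shanskii \cite{Ol} showed in 1978 that quadratic growth does occur. His groups have class two and satisfy $N \ge \frac18n^2$. The problem of closing the gap between $\frac18$ and $\frac12$ has remained open.

The same problem arises for other algebraic structures. For a Lie algebra $\fg$, we let $\alpha(\fg)$ be the largest dimension of an abelian subalgebra. Milentyeva \cite{Mi3} proved that the largest dimension of a complex Lie algebra with $\alpha(\fg)\le n$ lies between $\frac18n^2+O(n)$ and $\frac12n^2+O(n)$, and she obtained similar estimates for associative algebras. For finitely generated nilpotent groups, the question was posed by J.\,S.\ Wilson \cite[Problem 8.76]{KN}, and a quadratic lower bound was given in \cite{Mi1}.

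Nilpotent algebras of class two over an algebraically closed field are well understood. Their abelian subalgebras correspond to common isotropic subspaces of alternating forms, and the theorem of Buhler, Gupta and Harris \cite{BGH} on such subspaces leads to an exact answer with leading term $\frac18n^2$, see \cite{Mi2}. To our knowledge, the constant $\frac12$ has not been lowered without a restriction on the class, either for Lie algebras or for $p$-groups. Our first result determines the correct constant for algebras.

\bigskip

\begin{ThmA}
Let $k$ be an algebraically closed field and $n \ge 1$. Consider one of the following classes of finite-dimensional algebras over $k$:
\begin{enumerate}
\item[(a)] nilpotent Lie algebras,
\item[(b)] all Lie algebras, provided $\Char(k)=0$,
\item[(c)] associative algebras.
\end{enumerate}
Let $\lambda(n)$ be the largest dimension of an algebra in this class whose abelian (in case {\rm (c)}: commutative) subalgebras have dimension at most $n$. Then
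\[ \tfrac18n^2 \le \lambda(n) \le \tfrac18n^2+n\log_2n+12n.\]
\end{ThmA}

\bigskip
\noindent
The lower bound is the known one; the upper bound is new. It shows that every complex Lie algebra of dimension $N$ has an abelian subalgebra of dimension at least $\sqrt{8N}-O(\log N)$. For solvable Lie algebras, this subalgebra can be chosen to be an ideal. Over an arbitrary field, nilpotent Lie algebras satisfy $\dim\fg\le\frac14n^2+O(n\log n)$, and we give a field over which $\frac14$ is the correct constant (Section \ref{S:Fields}).

Our method bears some resemblance to the way in which Chang and Farnsteiner \cite{CF} study the variety of two-dimensional elementary abelian subalgebras of a restricted Lie algebra. They compare $\fg$ with the centralizer of a sandwich element $c$, that is, an element with $(\ad c)^2=0$. The Leibniz rule governs this centralizer, and subalgebras are moved into it along the pencil $t\id+\ad c$ by taking a limit in a Grassmannian, cf.\ \cite[(1.1.2), (2.3.2)]{CF}. We work with a whole ideal of sandwich elements, namely an abelian term of the lower central series, and with the stabilizer of a generic linear form on this ideal. The Leibniz rule, combined with a limit along a pencil, shows that the stabilizer has about half the nilpotency class of $\fg$, while its codimension is at most $n$. After $O(\log n)$ steps we arrive at class two, where the completeness of the Grassmannian provides large abelian subalgebras. The lemma on pencils is due to Flanders \cite{Fl}, and its application to generic stabilizers is in the spirit of Duflo and Vergne \cite{DV}.

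For finite groups there are no limits. An inequality between ranks takes their place and yields the following result.

\bigskip

\begin{ThmB}
Let $p$ be a prime and $G$ be a finite $p$-group whose abelian subgroups have order at most $p^n$. Then $G$ has a subgroup of class at most two and index at most $p^{3n^{3/2}}$, and
\[ \log_p|G| \le \tfrac14n^2+3n^{3/2}+n.\]
In particular, every group of order $p^N$ has an abelian subgroup of order at least $p^{2\sqrt{N}-9N^{1/4}}$.
\end{ThmB}

\bigskip
\noindent
Theorem B does not determine the optimal constant for $p$-groups. It confines this constant to the interval $[\frac18,\frac14]$ and shows that it is the same as for groups of class two. We obtain the same interval in Wilson's problem.

\emph{Unless stated otherwise, $k$ is an arbitrary field. Vector spaces and algebras have finite dimension, and associative algebras and their subalgebras need not have an identity element.}

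\bigskip

\section{Pencils of Linear Maps}
This section contains the linear algebra that is needed for both theorems.

\subsection{Passing to the limit}
The following lemma is due to Flanders \cite{Fl}. It says that a vector lying on all subspaces $\im(f+tg)$ for $t\ne0$ also lies on their limit at $t=0$.

\bigskip

\begin{Lem}\label{P1}
Suppose that $k$ is infinite, and let $f,g : X \lra Y$ be linear maps such that $\rk(f+tg)\le\rk f$ for all $t\in k$. Then $g(\ker f)\subseteq\im f$.
\end{Lem}

\begin{proof}
Choose $x_1,\ldots,x_r\in X$ such that $f(x_1),\ldots,f(x_r)$ is a basis of $\im f$. Given $x\in\ker f$, we consider the polynomial map
\[ k \lra \textstyle\bigwedge^{r+1}(Y) \ \ ; \ \ t \mapsto (f+tg)(x_1)\wedge\cdots\wedge(f+tg)(x_r)\wedge g(x).\]
For $t\ne0$ we have $g(x)=t^{-1}(f+tg)(x)$. Hence all $r+1$ factors belong to $\im(f+tg)$, and their product is zero. As $k$ is infinite, the map also vanishes at $t=0$. This means that $g(x)\in\im f$.
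\end{proof}

\bigskip

\subsection{A substitute for limits}
If $f$ is a homomorphism between modules of finite length over some ring, we write $\rk f$ for the length of $\im f$. Estimates of the following type are familiar from the study of spaces of matrices over small fields.

\bigskip

\begin{Lem}\label{P2}
Let $f,g : X\lra Y$ be homomorphisms between modules of finite length such that $\rk g\le\rk f$ and $\rk(f+g)\le\rk f$. Then the map $\bar g : \ker f\lra Y/\im f$ induced by $g$ satisfies $\rk\bar g\le\frac12\rk f$.
\end{Lem}

\begin{proof}
The sum $\im g+\im(f+g)$ contains $\im f+g(\ker f)$, which has length $\rk f+\rk\bar g$. The intersection $\im g\cap\im(f+g)$ contains $g(\ker f)$, which has length at least $\rk\bar g$. Consequently,
\[ \rk f+2\rk\bar g \le \rk g+\rk(f+g) \le 2\rk f. \qedhere\]
\end{proof}

\bigskip
\noindent
By a \emph{pairing} on $X\times W$ we mean either a bilinear form, where $X$ and $W$ are vector spaces, or a bicharacter with values in $\CC^\times$, where $X$ and $W$ are finite abelian $p$-groups. A pairing $b$ has a left kernel $X_b\subseteq X$ and a right kernel $W_b\subseteq W$. The quotients $X/X_b$ and $W/W_b$ are dual to each other, and their common length is the \emph{rank} of $b$.

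\bigskip

\begin{Cor}\label{P3}
Let $\cB$ be a group of pairings on $X\times W$, and let $b\in\cB$ be an element of maximal rank $r$.
\begin{enumerate}
\item The restriction of any $b'\in\cB$ to $X_b\times W_b$ has rank at most $\frac r2$.
\item If $\cB$ is a vector space of bilinear forms over an infinite field, then every $b'\in\cB$ vanishes on $X_b\times W_b$.
\end{enumerate}
\end{Cor}

\begin{proof}
Let $W^\ast$ be the dual space or the character group of $W$, and let $f,g : X\lra W^\ast$ be the homomorphisms defined by $b$ and $b'$. Then $\ker f=X_b$, and restriction identifies $W^\ast/\im f$ with $(W_b)^\ast$. Thus, $\bar g$ is the homomorphism defined by the restriction of $b'$ to $X_b\times W_b$. Now apply Lemma \ref{P2} and Lemma \ref{P1}, respectively.
\end{proof}

\bigskip

\section{Subalgebras of Class Two}
We write $\fh^1:=\fh$ and $\fh^{i+1}:=[\fh,\fh^i]$ for the lower central series of a Lie algebra $\fh$. Thus, $\fh$ has class at most $c$ if and only if $\fh^{c+1}=(0)$.

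\subsection{Stabilizers of linear forms}
Fix $i\ge1$. Every linear form $\xi$ on $\fh^i$ defines a pairing
\[ b_\xi : \fh\times\fh^i\lra k \ \ ; \ \ (x,w)\mapsto\xi([x,w]).\]
We denote its left kernel by $\fh_\xi$ and its right kernel by $W_\xi$.

\bigskip

\begin{Lem}\label{St1}
The following statements hold:
\begin{enumerate}
\item $\fh_\xi$ is a subalgebra of $\fh$ of codimension $\rk b_\xi$.
\item We have $(\fh_\xi)^i\subseteq W_\xi$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Let $x,y\in\fh_\xi$ and $w\in\fh^i$. Since $\fh^i$ is an ideal, we have
\[ \xi([[x,y],w])=\xi([x,[y,w]])-\xi([y,[x,w]])=0.\]

(2) The space $(\fh_\xi)^i$ is contained in $\fh^i$ and is spanned by iterated brackets $w$ of $i$ elements $y_1,\ldots,y_i\in\fh_\xi$. As $\ad$ is a homomorphism of Lie algebras, $\ad w$ is a linear combination of products $(\ad y_{\sigma(1)})\circ\cdots\circ(\ad y_{\sigma(i)})$, where $\sigma$ runs through the permutations of $\{1,\ldots,i\}$. Let $x\in\fh$. Applying the last $i-1$ factors of such a product to $x$ gives an element of $\fh^i$. Hence $[w,x]\in[\fh_\xi,\fh^i]\subseteq\ker\xi$, so that $w\in W_\xi$.
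\end{proof}

\bigskip

\begin{Prop}\label{St2}
Let $\fh$ be a Lie algebra and $i\ge1$. Then $\fh$ has a subalgebra of class at most $i$ and codimension at most $2\dim\fh^i$. If $k$ is infinite, there is one of codimension at most $\dim\fh^i$.
\end{Prop}

\begin{proof}
We put $r(\fh):=\max\{\rk b_\xi \ ; \ \xi\in(\fh^i)^\ast\}$. Then $r(\fh)\le\dim\fh^i$, and $r(\fh)=0$ if and only if $\fh^{i+1}=(0)$.

Choose $\xi$ with $\rk b_\xi=r(\fh)$. By Lemma \ref{St1}, $\fl:=\fh_\xi$ is a subalgebra of codimension $r(\fh)$ with $\fl^i\subseteq W_\xi$. Every linear form on $\fl^i$ extends to a linear form $\eta$ on $\fh^i$, and the associated pairing on $\fl\times\fl^i$ is a restriction of the pairing $b_\eta$ on $\fh_\xi\times W_\xi$. The pairings $b_\eta$ form a vector space, so Corollary \ref{P3} gives
\[ r(\fl)\le\tfrac12r(\fh),\]
and $r(\fl)=0$ if $k$ is infinite. In the latter case, $\fl$ is the desired subalgebra. In general, we repeat the construction until $r$ vanishes. The resulting subalgebra has codimension at most $r(\fh)(1+\frac12+\frac14+\cdots)\le2\dim\fh^i$.
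\end{proof}

\bigskip

\subsection{Halving the class}
We apply Proposition \ref{St2} to a term of the lower central series that is abelian, and hence small.

\bigskip

\begin{Thm}\label{Cl1}
Let $\fg$ be a nilpotent Lie algebra with $\alpha(\fg)\le n$, where $n\ge1$. If $k$ is infinite, then $\fg$ has a subalgebra of class at most two and codimension at most $n(\log_2n+2)$. If $k$ is finite, the same holds with $2n(\log_2n+2)$.
\end{Thm}

\begin{proof}
Let $\fh\subseteq\fg$ be a subalgebra of class $c\ge3$, and put $i:=\lfloor\frac c2\rfloor+1$. Since $[\fh^i,\fh^i]\subseteq\fh^{2i}=(0)$, we have $\dim\fh^i\le n$. This has two consequences. First, the terms $\fh^i\supsetneq\cdots\supsetneq\fh^c\supsetneq(0)$ are distinct, so that $\lceil\frac c2\rceil=c-i+1\le n$ and $c\le2n$. Secondly, Proposition \ref{St2} provides a subalgebra of $\fh$ of codimension at most $n$ (at most $2n$ if $k$ is finite), whose class $c'$ satisfies
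\[ c'-1\le i-1=\left\lceil\frac{c-1}{2}\right\rceil.\]
Thus, $c-1\le2^s$ implies $c'-1\le2^{s-1}$. Starting with $\fh=\fg$, we reach class at most two after no more than $\lceil\log_2(2n)\rceil\le\log_2n+2$ steps.
\end{proof}

\bigskip

\begin{Cor}\label{Cl2}
Suppose that $k$ is algebraically closed of characteristic $0$, and let $\fg$ be a solvable Lie algebra with $\alpha(\fg)\le n$, where $n\ge1$. Then $\fg$ has a subalgebra of class at most two and codimension at most $n(\log_2n+3)$.
\end{Cor}

\begin{proof}
Let $\fa$ be a maximal abelian ideal of $\fg$. Its centralizer $C_\fg(\fa)$ is an ideal. If $C_\fg(\fa)\ne\fa$, then Lie's Theorem provides a one-dimensional $\fg$-submodule of $C_\fg(\fa)/\fa$, whose preimage is a larger abelian ideal. Hence $\fg/\fa$ acts faithfully on $\fa$, and it does so by triangular matrices with respect to a suitable basis.

Let $\fn\subseteq\fg$ be the ideal of those elements whose matrices are strictly triangular. Its codimension is at most $\dim\fa\le n$. As $\fn/\fa$ is nilpotent and $\fn$ acts on $\fa$ by strictly triangular matrices, $\fn$ is nilpotent. Now apply Theorem \ref{Cl1} to $\fn$.
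\end{proof}

\bigskip

\section{Varieties of Abelian Subalgebras}
Let $V$ and $Z$ be vector spaces, and let $\omega\in\Hom(\bigwedge^2(V),Z)$. We denote by $\fg(\omega)$ the Lie algebra $V\oplus Z$ with bracket
\[ [v+z,v'+z']:=\omega(v,v').\]
Every Lie algebra of class at most two has this form, with $Z$ being its center. A subspace $U\subseteq V$ is \emph{isotropic} if $\omega(U,U)=(0)$. The maximal abelian subalgebras of $\fg(\omega)$ are the spaces $U\oplus Z$ with $U$ maximal isotropic. Hence
\[ \alpha(\fg(\omega))=\dim Z+\max\{\dim U \ ; \ U\subseteq V \ \text{isotropic}\}.\]

\subsection{Isotropic subspaces}
The results of this subsection are known in a sharper form, see \cite{BGH} and \cite{Mi2}. The versions that we need have short proofs, which we include.

\bigskip

\begin{Lem}\label{Is1}
Suppose that $k$ is algebraically closed. Let $m:=\dim V$, $z:=\dim Z$ and $d\ge1$.
\begin{enumerate}
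\item If $m-d<\frac12z(d-1)$, then some $\omega$ has no isotropic subspace of dimension $d$.
\item If $m\ge d(\lceil\frac z2\rceil+1)$, then every $\omega$ has an isotropic subspace of dimension $d$.
\end{enumerate}
\end{Lem}

\begin{proof}
We may assume that $d\le m$. Put $\cW:=\Hom(\bigwedge^2(V),Z)$ and consider the closed subvariety
\[ \cX:=\{(U,\omega)\in\Gr_d(V)\times\cW \ ; \ \omega(U,U)=(0)\}\]
together with its projection $\pi : \cX\lra\cW$.

(1) The variety $\cX$ is a vector bundle over $\Gr_d(V)$, of dimension $d(m-d)+\dim\cW-z\binom d2$. By assumption, this number is smaller than $\dim\cW$, so $\pi$ is not surjective.

(2) Enlarging $Z$ if necessary, we may assume that $z=2h$ is even. Since $\Gr_d(V)$ is complete, $\pi(\cX)$ is closed. It therefore suffices to show that $\pi(\cX)$ is dense.

We write $V=U\oplus U'$ with $\dim U=d$, and let $\cW_U\subseteq\cW$ be the space of those $\omega$ for which $U$ is isotropic. Each $\varphi\in\Hom(U,U')$ is extended to $V$ by $\varphi(U')=(0)$, so that $\id+\varphi$ is invertible. The morphism
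\[ \Psi : \Hom(U,U')\times\cW_U\lra\cW \ \ ; \ \ (\varphi,\omega)\mapsto\omega\circ\textstyle\bigwedge^2(\id+\varphi)\]
takes its values in $\pi(\cX)$. Its differential at $(0,\omega)$ is surjective provided the linear map
\[ \delta : \Hom(U,U')\lra\Hom(\textstyle\bigwedge^2(U),Z) \ \ ; \ \ \delta(\varphi)(u,u'):=\omega(\varphi(u),u')+\omega(u,\varphi(u'))\]
is surjective. In that case, $\Psi$ is dominant. It remains to find one such $\omega\in\cW_U$.

Let $u_1,\ldots,u_d$ be a basis of $U$, let $e_1,f_1,\ldots,e_h,f_h$ be a basis of $Z$, and let $t_1,\ldots,t_d\in k$ be distinct. Since $\dim U'\ge dh$, there are linearly independent vectors $w_{a,j}\in U'$ for $1\le a\le d$ and $1\le j\le h$. We choose $\omega\in\cW_U$ such that
\[ \omega(u_a,w_{a,j})=e_j+t_af_j \ \ \ \text{and} \ \ \ \omega(u_b,w_{a,j})=0 \ \ \text{for} \ b\ne a.\]
Fix $j$ and $a\ne b$. If $\varphi$ sends $u_b$ to $w_{a,j}$ and the other basis vectors to $0$, then $\delta(\varphi)$ takes the value $e_j+t_af_j$ on $u_a\wedge u_b$ and vanishes on the remaining basis vectors of $\bigwedge^2(U)$. Interchanging $a$ and $b$, we obtain a second such map, with value $-(e_j+t_bf_j)$ on $u_a\wedge u_b$. These two values span $ke_j\oplus kf_j$. Hence $\delta$ is surjective.
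\end{proof}

\bigskip

\begin{Prop}\label{Is2}
Suppose that $k$ is algebraically closed, and let $n\ge1$.
\begin{enumerate}
\item There is a Lie algebra $\fg$ of class at most two with $\alpha(\fg)\le n$ and $\dim\fg\ge\frac18n^2$.
\item If $\fg$ has class at most two and $\alpha(\fg)\le n$, then $\dim\fg\le\frac18n^2+2n$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) For $n=1$ take $\fg=k$. For $n\ge2$ we put $z:=\lfloor\frac n2\rfloor$, $d:=n-z+1$ and $m:=\lfloor\frac12z(n-z)\rfloor$. Lemma \ref{Is1}(1) provides $\omega$ with $\alpha(\fg(\omega))\le z+d-1=n$, and
\[ \dim\fg(\omega)=m+z\ge\tfrac18(n^2-1)-\tfrac12+1\ge\tfrac18n^2.\]

(2) We write $\fg=\fg(\omega)$, with $m$ and $z$ as before. Then $z\le n$, and there is no isotropic subspace of dimension $n-z+1$. Lemma \ref{Is1}(2) yields $m\le\frac12(n-z+1)(z+3)-1$, whence
\[ \dim\fg=m+z\le\tfrac12(n-z+3)(z+3)-4\le\tfrac18(n+6)^2-4\le\tfrac18n^2+2n. \qedhere\]
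\end{proof}

\bigskip

\subsection{Proof of Theorem A}
We use one result on semisimple Lie algebras over an algebraically closed field of characteristic $0$. According to Malcev \cite{Ma}, the simple Lie algebras have abelian subalgebras of the following dimensions:
\[ \begin{array}{c|ccccccccc}
\text{type} & A_\ell & B_\ell\ (\ell\ge3) & C_\ell & D_\ell & G_2 & F_4 & E_6 & E_7 & E_8\\ \hline
\text{dimension} & \lfloor\frac{(\ell+1)^2}{4}\rfloor & \binom{\ell}{2}+1 & \binom{\ell+1}{2} & \binom{\ell}{2} & 3 & 9 & 16 & 27 & 36
\end{array}\]
It follows that $\dim\fs\le7\alpha(\fs)$ for every semisimple Lie algebra $\fs$.

\begin{proof}[Proof of Theorem A]
In cases (a) and (b), the lower bound is Proposition \ref{Is2}(1). For (c), we take the same $\omega$ and choose a bilinear map $\beta : V\times V\lra Z$ with $\beta(v,v')-\beta(v',v)=\omega(v,v')$. The product $(v+z)(v'+z'):=\beta(v,v')$ on $V\oplus Z$ is associative, because all triple products vanish, and its commutator algebra is $\fg(\omega)$. We turn to the upper bounds.

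(a) By Theorem \ref{Cl1} and Proposition \ref{Is2}(2), a nilpotent Lie algebra $\fg$ with $\alpha(\fg)\le n$ satisfies
\[ \dim\fg\le\tfrac18n^2+n\log_2n+4n.\]

(b) Let $\fg=\fs\ltimes\fr$ be a Levi decomposition. Corollary \ref{Cl2} and Proposition \ref{Is2}(2) give $\dim\fr\le\frac18n^2+n\log_2n+5n$, while $\dim\fs\le7n$.

(c) Let $R$ be an associative algebra whose commutative subalgebras have dimension at most $n$. By Wedderburn's Principal Theorem, $R=S\oplus J$, where $J$ is the radical and $S$ is a subalgebra that is a product of matrix algebras. The algebra of $(\ell\times\ell)$-matrices has a commutative subalgebra of dimension $\lfloor\frac14\ell^2\rfloor+1$, so that $\dim S\le4n$. The commutator algebra of $J$ is a nilpotent Lie algebra. Each of its abelian subalgebras generates a commutative subalgebra of $R$, and thus has dimension at most $n$. Now (a) implies $\dim R\le\frac18n^2+n\log_2n+8n$.
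\end{proof}

\bigskip
\noindent
As in \cite[(2.1.1)]{CF}, Borel's fixed point theorem can be applied to the varieties of subalgebras that occur here. For abelian subalgebras of solvable Lie algebras, this argument is due to Burde and Ceballos \cite{BC}.

\bigskip

\begin{Cor}\label{A1}
Suppose that $k$ is algebraically closed of characteristic $0$. Let $\fg$ be a Lie algebra of dimension $N\ge1$, and put $n:=\alpha(\fg)$.
\begin{enumerate}
\item We have $n\ge\sqrt{8N}-4\log_2N-48$.
\item If $\fg$ is solvable, then $\fg$ has an abelian ideal of dimension $n$, and an ideal of class at most two and codimension at most $n(\log_2n+3)$.
\end{enumerate}
\end{Cor}

\begin{proof}
(1) Theorem A gives $8N\le n^2+8n\log_2n+96n\le(n+4\log_2n+48)^2$, and $n\le N$.

(2) The solvable subalgebra $\ad\fg$ of $\Der\fg=\Lie(\Aut(\fg))$ is contained in the Lie algebra of a Borel subgroup $B$ of $\Aut(\fg)^\circ$. For every $r$, the abelian subalgebras of dimension $r$ form a closed, $B$-stable subset of $\Gr_r(\fg)$, and so do the $r$-dimensional subalgebras of class at most two. If such a set is not empty, it contains a $B$-fixed point, which is an ideal of $\fg$. The assertion now follows from Corollary \ref{Cl2}.
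\end{proof}

\bigskip

\subsection{Other ground fields}\label{S:Fields}
The hypothesis that $k$ be algebraically closed was used for nilpotent Lie algebras only in class two. Without it, the constant changes.

\bigskip

\begin{Thm}\label{F1}
Let $\fg$ be a nilpotent Lie algebra over an arbitrary field with $\alpha(\fg)\le n$, where $n\ge1$. Then
\[ \dim\fg\le\tfrac14n^2+2n\log_2n+5n.\]
\end{Thm}

\begin{proof}
Let $\fh\subseteq\fg$ be a subalgebra of class at most two with center $Z$, and let $\fa$ be a maximal abelian subalgebra of $\fh$. Then $\fa$ contains $Z$ and is its own centralizer in $\fh$, so the bracket defines an embedding $\fh/\fa\hookrightarrow\Hom(\fa/Z,Z)$. This gives $\dim\fh\le\frac14n^2+n$. Now apply Theorem \ref{Cl1}.
\end{proof}

\bigskip
\noindent
The constant $\frac14$ cannot be improved in this generality.

\bigskip

\begin{Example}
Let $k:=\QQ(t_1,t_2,\ldots)$ be the rational function field in countably many variables, and let $z,d\ge1$. We choose a cyclic extension $E$ of $\QQ$ of degree $z$, a generator $\sigma$ of its Galois group, and a $\QQ$-basis $\varepsilon_1,\ldots,\varepsilon_z$ of $E$. We extend $\sigma$ to a $k$-linear automorphism of $Z:=E\otimes_\QQ k$, put $V:=Z^d$, and define
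\[ \omega(x,y):=\sum_{j=1}^dt_j\bigl(x_j\sigma(y_j)-\sigma(x_j)y_j\bigr).\]
We claim that every isotropic subspace of $V$ has dimension at most $d$. The argument imitates Springer's theorem on quadratic forms over valued fields.

Write $t_j=s_j^2$ and order the monomials in the $s_j$ lexicographically. We call $x\in V\smallsetminus\{0\}$ \emph{polynomial} if all $x_j$ belong to $E[t_1,t_2,\ldots]$. In that case, no two of the polynomials $s_1x_1,\ldots,s_dx_d$ have a monomial in common. Hence the leading monomial of their sum occurs in exactly one $s_jx_j$. We call this index $j$ the \emph{type} of $x$, and denote the leading coefficient by $c(x)\in E^\times$. If $x$ and $y$ have the same type, then the product of their leading monomials occurs in $\omega(x,y)$ with coefficient $c(x)\sigma(c(y))-\sigma(c(x))c(y)$. Thus, $\omega(x,y)=0$ implies $c(x)/c(y)\in\QQ$.

Suppose that $U\subseteq V$ is isotropic with $\dim U>d$. Choose a polynomial vector $x^{(1)}\in U$, of type $j_1$ say, and an index $l_1$ such that the $\varepsilon_{l_1}$-coordinate of $c(x^{(1)})$ is not zero. We pass to the subspace of those $x\in U$ for which the $\varepsilon_{l_1}$-coordinate of $x_{j_1}$ vanishes, and repeat this step. As the dimension drops by at most one each time, we obtain vectors $x^{(1)},\ldots,x^{(d+1)}$. Two of them, $x^{(a)}$ and $x^{(b)}$ with $a<b$, have the same type. The $\varepsilon_{l_a}$-coordinate is non-zero for $c(x^{(a)})$ and zero for $c(x^{(b)})$. Hence $c(x^{(a)})/c(x^{(b)})\notin\QQ$, a contradiction.

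For $n\ge2$, the choice $z:=\lceil\frac n2\rceil$ and $d:=\lfloor\frac n2\rfloor$ now gives $\alpha(\fg(\omega))\le n$ and $\dim\fg(\omega)=z(d+1)\ge\frac14n^2$.
\end{Example}

\bigskip
\noindent
The next consequence concerns Wilson's problem \cite[Problem 8.76]{KN}.

\bigskip

\begin{Cor}\label{F2}
Let $G$ be a finitely generated nilpotent group whose abelian subgroups have torsion-free rank at most $n\ge1$. Then the Hirsch length of $G$ is at most $\frac14n^2+2n\log_2n+5n$.
\end{Cor}

\begin{proof}
Passing to a subgroup of finite index, we may assume that $G$ is torsion-free. The Malcev correspondence associates to $G$ a nilpotent Lie algebra $\fg$ over $\QQ$, whose dimension is the Hirsch length of $G$. Every element of $\exp(\fg)$ has a positive power in $G$. Hence an abelian subalgebra of dimension $r$ gives rise to a free abelian subgroup of $G$ of rank $r$. Thus, $\alpha(\fg)\le n$, and Theorem \ref{F1} applies.
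\end{proof}

\bigskip

\section{Finite $p$-Groups}
In this section, $G$ is a finite $p$-group whose abelian subgroups have order at most $p^n$, where $n\ge1$. The lower central series of a group $H$ is denoted by $H=\gamma_1(H)\supseteq\gamma_2(H)\supseteq\cdots$.

Commutators in $G$ need not be bimultiplicative on the middle terms of this series. We therefore lower the class by one at a time, after a preliminary reduction to class $O(\sqrt n)$.

\subsection{Lowering the class}
The following well-known lemma, which goes back to Kaloujnine, plays the part of the Leibniz rule.

\bigskip

\begin{Lem}\label{G1}
Let $H_0\supseteq H_1\supseteq\cdots$ be normal subgroups of a group, and let $K$ be a subgroup such that $[H_j,K]\subseteq H_{j+1}$ for all $j\ge0$. Then $[H_j,\gamma_m(K)]\subseteq H_{j+m}$ for all $j\ge0$ and $m\ge1$.
\end{Lem}

\begin{proof}
We use induction on $m$. If the assertion holds for $m$, then $[[H_j,\gamma_m(K)],K]$ and $[[H_j,K],\gamma_m(K)]$ are contained in $H_{j+m+1}$. By the Three Subgroups Lemma, so is $[H_j,\gamma_{m+1}(K)]$.
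\end{proof}

\bigskip

\begin{Prop}\label{G2}
If $G$ has class $c\ge3$, then $G$ has a subgroup of class at most $c-1$ and index at most $p^{2n}$.
\end{Prop}

\begin{proof}
Since $2(c-1)>c$, the group $\gamma_{c-1}(G)$ is abelian and has order at most $p^n$. Let $H$ be a subgroup of $G$. As $\gamma_c(G)$ is central, every character $\chi : \gamma_c(G)\lra\CC^\times$ defines a pairing
\[ b_\chi : H/\gamma_2(H)\times\gamma_{c-1}(H)\lra\CC^\times \ \ ; \ \ (h\gamma_2(H),w)\mapsto\chi([h,w]).\]
These pairings form a group. We let $r(H)$ be the maximum of their ranks. Then $r(G)\le n$, and $r(H)=0$ if and only if $\gamma_c(H)=\{1\}$. We claim:

\medskip
($\ast$) \ \emph{There is a subgroup $K\subseteq H$ with $|H:K|=p^{r(H)}$ and $r(K)\le\frac12r(H)$.}

\medskip
\noindent
Choose $\chi$ such that $b_\chi$ has rank $r(H)$. Let $K/\gamma_2(H)$ be its left kernel and $W\subseteq\gamma_{c-1}(H)$ be its right kernel. Then $|H:K|=p^{r(H)}$. The subgroup $C:=\ker\chi$ is central in $G$, and $[\gamma_{c-1}(H),K]\subseteq C$. We may therefore apply Lemma \ref{G1} in the group $HC$ to the series
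\[ H_j:=\gamma_{j+1}(H)C \ \ \ (0\le j\le c-2), \ \ \ \ \ \ H_j:=C \ \ \ (j\ge c-1).\]
This gives $[H,\gamma_{c-1}(K)]\subseteq C$, that is, $\gamma_{c-1}(K)\subseteq W$. By Corollary \ref{P3}(1), each $b_\eta$ has rank at most $\frac12r(H)$ on $K/\gamma_2(H)\times W$. Restricting the second argument to $\gamma_{c-1}(K)$ does not increase the rank, so that $r(K)\le\frac12r(H)$. \hfill $\diamond$

\medskip
\noindent
Starting with $H=G$, we apply ($\ast$) repeatedly until $r$ vanishes. The resulting subgroup has class at most $c-1$, and the logarithm of its index to the base $p$ is at most $n(1+\frac12+\frac14+\cdots)\le2n$.
\end{proof}

\bigskip

\begin{Lem}\label{G3}
Let $s\ge1$ be an integer and put $t:=\lceil\frac ns\rceil$. Then $G$ has a subgroup of class at most $2t-1$ and index at most $p^{n(s-1)/2}$.
\end{Lem}

\begin{proof}
Let $A$ be a maximal abelian normal subgroup of $G$, so that $C_G(A)=A$ and $|A|\le p^n$. There are normal subgroups
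\[ A=A_0\supseteq A_1\supseteq\cdots\supseteq A_t=\{1\}\]
of $G$ with $|A_{j-1}/A_j|=p^{s_j}$ and $0\le s_j\le s$. We put $H:=\bigcap_{j=1}^tC_G(A_{j-1}/A_j)$.

A $p$-group of automorphisms of a group of order $p^u$ stabilizes a chief series and acts trivially on its factors. Counting the possible images of $u$ generators adapted to this series, we see that its order is at most $p^{u(u-1)/2}$. Consequently,
\[ \log_p|G:H|\le\sum_{j=1}^t\tfrac12s_j(s_j-1)\le\tfrac12n(s-1).\]
Lemma \ref{G1} yields $[A,\gamma_t(H)]=\{1\}$, so that $\gamma_t(H)\subseteq A$. It follows that $\gamma_{t+j}(H)\subseteq A_j$ for $0\le j\le t$. In particular, $\gamma_{2t}(H)=\{1\}$.
\end{proof}

\bigskip

\subsection{Proof of Theorem B}
It remains to balance the two reductions.

\begin{proof}[Proof of Theorem B]
We may assume that $G\ne\{1\}$. Put $s:=\lceil\sqrt{8n}\rceil$ and $t:=\lceil\frac ns\rceil$. Lemma \ref{G3} provides a subgroup of class at most $2t-1$. After at most $2(t-1)\le\frac{2n}{s}$ applications of Proposition \ref{G2}, we arrive at a subgroup $K$ of class at most two with
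\[ \log_p|G:K|\le\tfrac12n(s-1)+\frac{4n^2}{s}\le2\sqrt2\,n^{3/2}\le3n^{3/2}.\]

Let $Z$ be the center of $K$, and let $A$ be a maximal abelian subgroup of $K$. Then $Z\subseteq A=C_K(A)$, and taking commutators defines an embedding $K/A\hookrightarrow\Hom(A/Z,Z)$. If $|A|=p^a$ and $|Z|=p^z$, the latter group has order at most $p^{(a-z)z}$. Since $a\le n$, we obtain $\log_p|K|\le\frac14n^2+n$. This proves the bound on $|G|$.

Finally, suppose that $|G|=p^N$, and let $p^n$ be the largest order of an abelian subgroup of $G$. By the above, $N\le(\frac12n+3\sqrt n)^2$, so that $n\ge2\sqrt N-6\sqrt n$. If $n\ge2\sqrt N$, there is nothing to prove. Otherwise, $6\sqrt n\le6\sqrt2\,N^{1/4}\le9N^{1/4}$.
\end{proof}

\bigskip

\begin{Remarks}
(1) Let $f_p(n)$ be the maximum of $\log_p|G|$ over all finite $p$-groups whose abelian subgroups have order at most $p^n$, and let $f_{p,2}(n)$ be the maximum over those of class at most two. Theorem B shows that
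\[ f_{p,2}(n)\le f_p(n)\le f_{p,2}(n)+3n^{3/2}\]
for every prime $p$. Thus, any improvement of Ol'shanskii's constant $\frac18$ can already be realized in class two.

(2) We do not know where $f_{p,2}(n)/n^2$ lies asymptotically within $[\frac18,\frac14]$. For Lie algebras of class two, both ends of this interval occur, depending on the ground field, by Proposition \ref{Is2} and the example in Section \ref{S:Fields}. The case of finite fields is not decided by these results, and neither is the case of $\QQ$, which governs Wilson's problem.
\end{Remarks}

\bigskip

\end{document}
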